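\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=1in]{geometry}
\usepackage[sc,center,medium]{titlesec}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{\normalfont\scshape Theorem}[section]
\newtheorem{corollary}{\normalfont\scshape Corollary}[section]
\newtheorem{lemma}{\normalfont\scshape Lemma}[section]
\newtheorem{assumption}{\normalfont\scshape Assumption}[section]
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\x}{\mathsf{x}}
\newcommand{\CI}{\mathrm{CI}}
\newcommand{\X}{\mathcal{X}_n}

\begin{document}

\title{\textsc{locally optimal confidence intervals\\ for multivariate convex regression}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Convexity can replace smoothness assumptions in nonparametric regression, but it leaves the size of the smoothing bias unknown. With one regressor, there is a confidence interval that is valid for all convex functions and is, at each of them, as short as any valid interval up to a constant. We prove that such an interval exists for any number of regressors. It builds on the rescaled bootstrap bias correction of Cavaliere, Gon\c{c}alves, Nielsen, and Zanelli (2025): under convexity, a local average of residuals determines the bias up to a factor between $2/3$ and~$2$. Coverage holds in finite samples. The optimal length is given by an explicit volume formula, and it is attained with no logarithmic loss and with no knowledge of the design density, its support, or the directions in which the function bends.

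\bigskip\noindent\textsc{Keywords}: Adaptive inference; bias correction; convex regression; honest confidence intervals; Macbeath regions; shape restrictions.

\bigskip\noindent\textsc{JEL codes}: C12; C14.
\end{abstract}

\section{introduction}

Economic theory often implies that a regression function is convex or concave. Cost, profit, and production functions are the standard examples (Matzkin, 1994). Such a restriction permits estimation without a functional form (Hildreth, 1954; Kuosmanen, 2008; Seijo and Sen, 2011). Inference is harder, since the bias of a good estimator is as large as its standard error and depends on the unknown local shape. For a single regressor there are several solutions. D\"umbgen (2003) gives confidence bands that are valid in finite samples, and Deng, Han, and Sen (2023) derive pivotal intervals from the least squares estimator. Cai, Low, and Xia (2013) construct an interval that is \emph{honest}, meaning valid for every convex function, and \emph{locally optimal}: at each convex function, its expected length is within a constant factor of the least that any honest interval can achieve at that function. Nothing comparable is possible over the usual smoothness classes (Low, 1997).

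Much less is known with $d\ge2$ regressors. Pointwise intervals are available under coordinatewise monotonicity (Deng, Han, and Zhang, 2021; Wang and Ghosal, 2023). Under convexity, the closest work we know is Datta, Mukherjee, and Sen (2024). They obtain honest bands in the white noise model that adapt to H\"older smoothness and to the number of relevant coordinates. Their windows are aligned with the coordinate axes, and the widths carry logarithmic factors, as is natural for bands. To our knowledge, it has remained open whether a locally optimal interval exists for any $d\ge2$. The new difficulty is that convexity favors no coordinate system. The right window may be long, thin, and tilted, so a whole bandwidth matrix must be learned from the data, among a number of effectively distinct candidates that is polynomial in the sample size~$n$.

This paper settles the question in every dimension. We start from an idea of Cavaliere, Gon\c{c}alves, Nielsen, and Zanelli (2025), who study robust bias correction (Calonico, Cattaneo, and Farrell, 2018) for smooth functions of one regressor. Their bootstrap estimate of the bias is a local average of residuals and involves no higher-order fit. At a boundary point it has the wrong mean, but only by a known factor. They multiply it by the appropriate constant and studentize the corrected statistic.

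Our first contribution is a version of this correction that needs no Taylor expansion. For a suitable local linear fit, the ratio of the bias to the mean of the residual average lies between $2/3$ and $2$. This holds for every convex function, every design, and every bandwidth matrix. Correcting with one factor at each endpoint gives an interval that is honest in finite samples. That convexity allows the bias to be bounded from both sides is already central to D\"umbgen (2003) and Cai et al.\ (2013).

The second contribution is to identify the shortest achievable length. It is a number $\tau_n$ determined by the volume of the set on which the second difference of the regression function is small. This set is essentially a section of a Macbeath region of the epigraph (Macbeath, 1952), and the lower bound adapts classical arguments on minimal caps of convex bodies (B\'ar\'any and Larman, 1988).

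The third and main contribution is a bandwidth matrix that attains $\tau_n$. It minimizes the absolute bias estimate plus one standard error, in the general spirit of Lepski (1990) but with no logarithmic penalty. None is needed because all windows with small bias lie inside one convex set of controlled volume. The number of serious competitors therefore does not grow with~$n$. Table~\ref{tab} lists some of the resulting lengths. For example, at $g(x)=(x_1+\dots+x_d)^2$ our interval has length of order $n^{-2/5}$, whereas balancing bias and variance over axis-aligned windows gives $n^{-2/(d+4)}$.

\begin{table}[t]
\caption{Order of the length of the proposed interval}
\label{tab}
\smallskip
\begin{tabular*}{\textwidth}{@{\extracolsep{\fill}}ll}
\toprule
Shape of the regression function $g$ at the evaluation point & Length\\
\midrule
Affine in a neighborhood & $n^{-1/2}$\\
Positive definite Hessian & $n^{-2/(d+4)}$\\
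$g(x)=G(\Lambda x)$, $\Lambda$ is $r\times d$ of rank $r$, $G$ has positive definite Hessian & $n^{-2/(r+4)}$\\
Piecewise affine, with a subdifferential of dimension $k$ & $n^{-1/(k+2)}$\\
\bottomrule
\end{tabular*}

\smallskip
{\footnotesize \emph{Notes}: One procedure attains all entries, without knowing $\Lambda$, $r$, or $k$. No honest interval improves on any of them.}
\end{table}

Section~\ref{sec2} develops the bias correction. Section~\ref{sec3} gives the lower bound, the bandwidth matrix, and the optimality result. Section~\ref{sec4} treats errors of unknown scale, Section~\ref{sec5} discusses implementation, and Section~\ref{sec6} concludes. Notation and proofs are in the appendix.

\section{robust bias correction under convexity}
\label{sec2}

\subsection{preliminaries}

We observe a random sample $(y_i,x_i)$, $i=1,\dots,n$, $n\ge2$, with
\[
y_i=g(x_i)+\varepsilon_i ,
\]
and write $\X:=(x_1,\dots,x_n)$. The regressors take values in a compact convex set $D\subset\RR^d$. The target is $g(\x)$ at an interior point $\x$ of~$D$.

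\begin{assumption}\label{A1}
(i) $g:D\to\RR$ is convex. (ii) For a known $\sigma>0$, $\E[e^{\lambda\varepsilon_i}|x_i]\le e^{\lambda^2\sigma^2/2}$ for all $\lambda\in\RR$.
\end{assumption}

\begin{assumption}\label{A2}
For some $\rho\ge1$, $x_i$ has a density $f$ with $1/(\rho|D|)\le f\le\rho/|D|$ on $D$.
\end{assumption}

Assumption~\ref{A1} allows heteroskedasticity, and it imposes no bound on $g$ or its slope. Assumption~\ref{A2} is needed only for results on length, and the procedure does not use $f$, $\rho$, or~$D$.

The local shape of $g$ enters through the sets
\begin{equation}\label{M}
M_t:=\Big\{v\in\RR^d:\ \x\pm v\in D,\ \ \tfrac12\big(g(\x+v)+g(\x-v)\big)-g(\x)\le t\Big\},\qquad t\ge0 .
\end{equation}
Each $M_t$ is convex and symmetric about zero.

Consider for a moment a linear smoother $\hat g(\x)=\sum_iw_iy_i$. If bootstrap data are generated around the fitted values $\hat g(x_i)$, the bootstrap estimate of its bias is $\sum_iw_i\{\hat g(x_i)-y_i\}$, which is also the correction made by twicing (Tukey, 1977). Cavaliere et al.\ (2025, Section~4) subtract $Q$ times this estimate, where $Q$ is the ratio of two known constants in the expansions of the true and the bootstrap bias. They show that the resulting interval is a prepivoted bootstrap interval that can be computed in closed form. For a general convex function there is no expansion and no single correct $Q$. We now show that there is a known range of values that always contains the correct one.

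\subsection{a bracketing result}
\label{sec22}

Let $I:=[-1,1]^d$ and $\kappa:=6d+4$. With $e_1,\dots,e_d$ the unit vectors, let $a_k:=(\kappa-1)e_k$ for $k=1,\dots,d$ and $a_0:=-(a_1+\dots+a_d)$. A nonsingular $d\times d$ bandwidth matrix $H$ defines a central cell and $d+1$ outer cells,
\[
W_{\mathsf c}:=\x+HI,\qquad W_k:=\x+H(a_k+I),\quad k=0,\dots,d .
\]
These are disjoint parallelepipeds contained in $\x+\kappa HI$.

Fix a subsample. Let $m$ be the smallest number of its observations in any of the $d+2$ cells, and suppose that $m\ge1$. Let $(\bar x_{\mathsf c},\bar y_{\mathsf c})$ and $(\bar x_k,\bar y_k)$ be the cell averages. Let $\hat\ell$ be the affine function with $\hat\ell(\bar x_k)=\bar y_k$ for $k=0,\dots,d$, which is well defined by part~(i) of the lemma below. We estimate $g(\x)$ by $\hat\ell(\x)$, and we estimate its bias by the average of $\hat\ell(x_i)-y_i$ over the central cell,
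\[
\hat B:=\hat\ell(\bar x_{\mathsf c})-\bar y_{\mathsf c}.
\]
Define $\ell$ and $B$ like $\hat\ell$ and $\hat B$, with $g(x_i)$ in place of $y_i$. The conditional bias of $\hat\ell(\x)$ is then $b:=\ell(\x)-g(\x)$.

\begin{lemma}\label{bracket}
Let $g$ be convex and $m\ge1$. Then:
\begin{itemize}
\item[(i)] the convex hull of $\bar x_0,\dots,\bar x_d$ contains $\x+2HI$;
\item[(ii)] $b\ge0$ and $\tfrac23B\le b\le2B$;
\item[(iii)] $2HI\subset M_b$;
\item[(iv)] if $\kappa HI\subset M_t$, then $b\le2t$.
\end{itemize}
\end{lemma}

Part~(ii) delivers coverage. Parts (iii) and (iv) say that the bias is of order at most $t$ exactly when the window fits inside a fixed multiple of $M_t$. They will deliver optimal length.

\subsection{honest intervals}

For $Q\in[0,2]$ define the corrected estimator $\hat g(Q):=\hat\ell(\x)-Q\hat B$. Let $\lambda_0(x),\dots,\lambda_d(x)$ be the barycentric coordinates of $x$ relative to $\bar x_0,\dots,\bar x_d$. Then
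\begin{equation}\label{weights}
\hat B=\sum_{k=0}^d\lambda_k(\bar x_{\mathsf c})\bar y_k-\bar y_{\mathsf c},\qquad
\hat g(Q)=Q\bar y_{\mathsf c}+\sum_{k=0}^d\{\lambda_k(\x)-Q\lambda_k(\bar x_{\mathsf c})\}\bar y_k=:\sum_iw_i(Q)y_i .
\end{equation}
By Lemma~\ref{bracket}(i), $\lambda(\x)$ and $\lambda(\bar x_{\mathsf c})$ are probability vectors. The absolute coefficients of the cell means thus sum to $2$ in $\hat B$, and to at most $5$ in $\hat g(Q)$. In particular, the standard error of the corrected estimator satisfies
\begin{equation}\label{se}
s(Q):=\sigma\Big(\sum_iw_i(Q)^2\Big)^{1/2}\le5\sigma/\sqrt m .
\end{equation}
For $\alpha\in(0,1/2)$ and $q_\alpha:=\{2\log(2/\alpha)\}^{1/2}$, let
\begin{equation}\label{CIH}
\CI(H):=\big[\,\hat g(2)-q_\alpha s(2),\ \ \hat g(\tfrac23)+q_\alpha s(\tfrac23)\,\big],
\end{equation}
with $\CI(H):=\RR$ if $m=0$. Each endpoint is that of a robust bias-corrected interval, with the least favorable value of $Q$ on its side.

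\begin{theorem}\label{cover}
Let Assumption~\ref{A1} hold, and let $H$ be any function of $\X$ and of the outcomes outside the subsample. Then $\PP(g(\x)\in\CI(H)\,|\,\X)\ge1-\alpha$. If the errors are conditionally $N(0,\sigma^2)$, the same holds with $q_\alpha$ replaced by the normal quantile $z_{1-\alpha/2}$.
\end{theorem}

\section{locally optimal inference}
\label{sec3}

\subsection{the benchmark}

Let $V(t):=|M_t|/|D|$ and $\varphi(t):=V(t)\min\{1,t^2/\sigma^2\}$. For any real $n>0$ define
\begin{equation}\label{tau}
\tau_n=\tau_n(g,\x):=\inf\{t>0:\ n\varphi(t)\ge1\},\qquad \inf\emptyset:=\infty .
\end{equation}
For fixed $g$ and $\x$ we have $\tau_n\to0$. Once $\tau_n\le\sigma$, it solves $t=\sigma/\sqrt{nV(t)}$, so it equates the bias and the standard error of an average over $\x+M_t$. The minimum in $\varphi$ covers the case where that set is likely to contain no observation.

Call an interval honest if it covers $g(\x)$ with probability at least $1-\alpha$ for every convex $g$, at the given design density and error distribution. The following bound applies even to honest intervals that are tailored to one particular~$g$.

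\begin{theorem}\label{lower}
Let Assumption~\ref{A2} hold, with $N(0,\sigma^2)$ errors independent of the regressors. For $\delta\in(0,1)$ let $K:=2\rho(d+1)^d(d+2)^2/\delta^2$. Then, for every $n$, $\x$, and convex $g$:
\begin{itemize}
\item[(i)] every honest interval $\CI$ satisfies $\PP_g(|\CI|\ge\tau_{Kn})\ge1-2\alpha-\delta$;
\item[(ii)] if $\tau_{Kn}<\infty$, there is a convex $\tilde g$ such that every estimator of the value at $\x$ errs by at least $\tau_{Kn}/2$, with probability at least $(1-\delta)/2$, under $g$ or under~$\tilde g$.
\end{itemize}
\end{theorem}

\subsection{the bandwidth matrix}
\label{sec32}

Split the sample into two folds, consisting of the first $\lfloor n/2\rfloor$ observations and the rest. A subscript $1$ or $2$ indicates that a quantity of Section~\ref{sec22} is computed on that fold. Let $\gamma:=2/\kappa$ and $m(H):=\min\{m_1(H),m_2(\gamma H)\}$. We select
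\begin{equation}\label{select}
\hat H\in\operatorname*{arg\,min}_{H:\ m(H)\ge1}\ \mathcal C(H),\qquad
\mathcal C(H):=|\hat B_1(H)|+\frac{\sigma}{\sqrt{m(H)}} .
\end{equation}
The criterion and the final interval depend on $H$ only through the assignment of observations to cells. There are finitely many assignments, so the minimum is attained, and we break ties by a fixed ordering of them.

Let $\CI_n$ be the interval \eqref{CIH}, and let $\hat g_n$ be the estimator $\hat g(1)$, both computed on the second fold with bandwidth matrix $\gamma\hat H$. If no $H$ has $m(H)\ge1$, set $\CI_n:=\RR$ and $\hat g_n:=0$. The factor $\gamma$ places the second-fold cells inside the region where, by Lemma~\ref{bracket}(iii), the first fold controls~$g$.

Since $\hat H$ does not use the second-fold outcomes, $\CI_n$ is honest by Theorem~\ref{cover}. Our main result bounds its length.

\begin{theorem}\label{upper}
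Let Assumptions~\ref{A1} and~\ref{A2} hold. There are constants $C,c>0$, depending only on $(d,\rho,\alpha)$, such that for every $n\ge2$, $\x$, convex $g$, and $u\ge1$,
\[
\PP\Big(|\CI_n|+|\hat g_n-g(\x)|>C\sqrt u\,\tau_{n/u}\Big)\le Ce^{-cu}.
\]
\end{theorem}

To see why no logarithm appears, compare \eqref{select} with its value at a window fitted to $M_{\tau_n}$. The comparison shows that the selected cells hold on the order of $\sigma^2/\tau_n^2$ observations or more. Suppose that the selected window nevertheless had bias near $2^j\tau_n$. By Lemma~\ref{bracket}(iii) it would lie in a multiple of $2^jM_{\tau_n}$, a fixed set holding on the order of $2^{jd}\sigma^2/\tau_n^2$ observations or fewer. The largest noise among such windows is of order $\sqrt j\,\tau_n$. For large $j$ this is too little to conceal the bias.

\subsection{optimality}

Theorems~\ref{lower} and~\ref{upper} match up to constant factors in the length and in the sample size. They also give a direct comparison of expected lengths. With a random design, $\CI_n=\RR$ has positive probability, so we truncate lengths at~$\sigma$. By \eqref{tail} in the appendix, the truncation binds with probability at most $Ce^{-c\sigma/\tau_n}$.

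\begin{corollary}\label{optimal}
Under Assumptions~\ref{A1} and~\ref{A2}, for every $n\ge2$, $\x$, and convex $g$,
\[
\E\big[|\CI_n|\wedge\sigma\big]+\E\big[|\hat g_n-g(\x)|\wedge\sigma\big]\le C(\tau_n\wedge\sigma).
\]
If the errors are $N(0,\sigma^2)$ and independent of the regressors, then
\[
\E_g\big[|\CI_n|\wedge\sigma\big]\le C\inf_{\CI\text{ honest}}\E_g\big[|\CI|\wedge\sigma\big],
\]
and both sides are of exact order $\tau_n\wedge\sigma$. The constants depend only on $(d,\rho,\alpha)$.
\end{corollary}

This is the multivariate counterpart of the theorem of Cai et al.\ (2013), and the bound for $\hat g_n$ together with Theorem~\ref{lower}(ii) is the counterpart of the estimation result of Cai and Low (2015). The constants do not depend on the shape of $D$ or on how close $\x$ is to its boundary.

If $V(t)\asymp t^\beta$ as $t\to0$, then $\tau_n\asymp n^{-1/(2+\beta)}$. The entries of Table~\ref{tab} correspond to $\beta=0$, $d/2$, $r/2$, and~$k$; see Appendix~\ref{appC3}. At a vertex of a piecewise affine function the rate is as slow as $n^{-1/(d+2)}$. The next result shows that such points are too rare to affect the average length, whatever the function and the support.

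\begin{corollary}\label{average}
Let Assumptions~\ref{A1} and~\ref{A2} hold, and let $0\le g\le\Gamma$ for some $\Gamma\ge\sigma$. Write $\CI_n(\x)$ for the interval at~$\x$. Then
\[
\frac1{|D|}\int_D\E\big[|\CI_n(\x)|\wedge\sigma\big]\,d\x\le C\,\Gamma^{d/(d+4)}\big(\sigma^2/n\big)^{2/(d+4)},
\]
where $C$ depends only on $(d,\rho,\alpha)$. The same bound holds with $|\hat g_n(\x)-g(\x)|$ in place of $|\CI_n(\x)|$.
\end{corollary}

No honest interval improves on this rate in $n$ at a strictly convex quadratic $g$, by Corollary~\ref{optimal}, the second row of Table~\ref{tab}, and Fatou's lemma.

\section{inference with unknown error scale}
\label{sec4}

The interval $\CI_n$ needs an upper bound $\sigma$ on the scale of the errors. For symmetric errors this can be avoided by combining Lemma~\ref{bracket} with the device of Kuchibhotla, Balakrishnan, and Wasserman (2024), who form intervals from the range of independent estimates.

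Let $2\le J<n$, and split the sample into $J+1$ folds whose sizes differ by at most one. Select $\hat H$ by \eqref{select}, where $m(H)$ is now the minimum of $m_1(H)$ and $m_r(\gamma H)$, $r=2,\dots,J+1$, and $\sigma$ is any positive number. Compute $\hat g_r(Q)$ on fold $r$ with bandwidth matrix $\gamma\hat H$, and let
\[
\CI_n^J:=\Big[\min_{r\ge2}\hat g_r(2),\ \max_{r\ge2}\hat g_r(\tfrac23)\Big],
\]
or $\CI^J_n:=\RR$ if no $H$ has $m(H)\ge1$.

\begin{theorem}\label{scale}
(i) If $g$ is convex and $\varepsilon_i$ is symmetric about zero given $x_i$, then $\PP(g(\x)\in\CI_n^J\,|\,\X)\ge1-2^{1-J}$.
(ii) If Assumptions~\ref{A1} and~\ref{A2} hold with $\sigma$ replaced by $K\sigma$ in Assumption~\ref{A1}(ii), for some $K\ge1$, then $\PP(|\CI_n^J|>C\sqrt u\,\tau_{n/u})\le Ce^{-cu}$ for all $u\ge1$, with constants depending only on $(d,\rho,J,K)$.
\end{theorem}

Part~(i) needs no moments and allows any form of heteroskedasticity. A wrong value of $\sigma$ in \eqref{select} can affect the length but not the coverage.

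\section{guidance for applied researchers}
\label{sec5}

\noindent\textsc{concavity.} For a concave function, apply the procedure to $-y_i$. If monotonicity is also known, the interval remains valid, but our lower bound does not cover that smaller class.

\medskip\noindent\textsc{error scale.} Use $\CI_n$ when a bound is available. For outcomes confined to an interval, half its length is a valid~$\sigma$. With symmetric errors of unknown scale, $J=6$ gives coverage above 96\%.

\medskip\noindent\textsc{computation.} No resampling is involved. Cell membership is decided by the signs of $O(n)$ affine functions of the entries of $H^{-1}$. For fixed $d$ there are therefore $O(n^{d^2})$ assignments, and they can be listed in polynomial time as the faces of a hyperplane arrangement. This is expensive unless $d$ is small. A cheaper search that ignores the second-fold outcomes retains exact coverage, by Theorem~\ref{cover}. If it comes within a constant factor of the minimum in \eqref{select}, the proof of Theorem~\ref{upper} also applies.

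\medskip\noindent\textsc{constants.} The cells were chosen to keep the proofs short. The constants in our length bounds are not optimized and grow quickly with~$d$, and we report no simulation evidence.

\section{conclusions}
\label{sec6}

A bias estimate that is correct only up to a bounded factor is enough for honest inference. Convexity supplies such an estimate for windows of every shape and orientation. It also confines the windows with small bias to a single convex set, which makes the choice among them cost only a constant. Together, these facts give a confidence interval that is locally optimal at every convex function in every dimension.

Three questions remain. The first is the best dependence of the constants on~$d$. The second is local optimality when concavity is combined with monotonicity, as in production analysis. The third is whether the same geometry yields locally optimal intervals for multivariate log-concave densities.

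\appendix
\section*{APPENDIX}

\section{notation}

We write $|\cdot|$ for the volume of a set, the length of an interval, or the Euclidean norm of a vector. An interval whose lower endpoint exceeds its upper endpoint is empty and has length zero. Also, $a\wedge b:=\min\{a,b\}$, $a_+:=\max\{a,0\}$, and $a\asymp b$ means that $a/b$ is bounded away from zero and infinity. The constants $C,c>0$ may change between occurrences and, unless stated otherwise, depend only on $(d,\rho,\alpha)$. Numbered constants stay fixed.

A random variable $\xi$ is $s$-sub-Gaussian if $\E e^{\lambda\xi}\le e^{\lambda^2s^2/2}$ for all $\lambda$. In that case $\PP(\xi>zs)\le e^{-z^2/2}$ for $z\ge0$, and likewise for $-\xi$. Except in the proof of Corollary~\ref{average}, we translate the regressors so that $\x=0$.

\section{preliminaries}

\subsection{results from the literature}

\begin{itemize}
\item[(F1)] A symmetric convex body $M\subset\RR^d$ contains a centered ellipsoid $E$ with $M\subset\sqrt d\,E$ (John, 1948).

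\item[(F2)] A convex body $G\subset\RR^d$ with centroid zero satisfies $-G\subset dG$ (Bonnesen and Fenchel, 1934, \S34).

\item[(F3)] Let $\mathcal K\subset\RR^k$ be a convex body and $\epsilon>0$. The union of all sets $\mathcal K\cap\mathcal H$, with $\mathcal H$ a closed half-space and $|\mathcal K\cap\mathcal H|\le\epsilon|\mathcal K|$, has volume at most $C_k\epsilon^{2/(k+1)}|\mathcal K|$ (B\'ar\'any and Larman, 1988; see also B\'ar\'any, 2008).

\item[(F4)] Let $(\xi_A)$ be indexed by a finite metric space with diameter $\Delta$ and covering numbers $N(r)$. Suppose each increment is sub-Gaussian, with parameter equal to the distance between the indices. Then, with probability at least $1-2e^{-w^2}$, all increments are at most $C\{\int_0^\Delta\sqrt{\log N(r)}\,dr+w\Delta\}$, with $C$ absolute (Vershynin, 2018, Theorem~8.1.6).

\item[(F5)] A class of subsets of an $N$-point set with VC dimension at most $\nu$ has covering numbers at most $(2\sqrt N/r)^{C\nu}$, for $0<r<\sqrt N$, in the metric $\{\#(A\triangle A')\}^{1/2}$, with $C$ absolute (Vershynin, 2018, Theorem~8.3.18).
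\end{itemize}

\subsection{auxiliary lemmas}

\begin{lemma}\label{Lsets}
Let $g$ be convex, $t>0$, and $K\ge1$.
(i) $M_t$ is bounded, contains a neighborhood of zero, and satisfies $M_t\subset M_{Kt}\subset KM_t$.
(ii) $\tau_n>0$, $n\varphi(t)\le1$ for $t\le\tau_n$, and $n\varphi(\tau_n)=1$ if $\tau_n<\infty$.
(iii) $\tau_{Kn}\ge(\tau_n\wedge\sigma)/\sqrt K$. If $\sqrt K\tau_n\le\sigma$, then $\tau_{n/K}\le\sqrt K\tau_n$.
\end{lemma}

\begin{proof}
The function $\psi(v):=\{g(v)+g(-v)\}/2-g(0)$ on $D\cap(-D)$ is convex, continuous at zero, and has $\psi(0)=0$. Hence $\psi(v/K)\le\psi(v)/K$, and (i) follows. It implies $0<V(t)\le V(Kt)\le K^dV(t)$. So $\varphi$ is continuous and nondecreasing, and $\varphi(t)\le t^2/\sigma^2$. This gives~(ii).

For (iii), let $t_0:=\tau_n\wedge\sigma$. If $t<t_0/\sqrt K$, then $Kn\varphi(t)<nV(t_0)t_0^2/\sigma^2=n\varphi(t_0)\le1$. If $\sqrt K\tau_n\le\sigma$, then $(n/K)\varphi(\sqrt K\tau_n)=nV(\sqrt K\tau_n)\tau_n^2/\sigma^2\ge n\varphi(\tau_n)=1$.
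\end{proof}

\begin{lemma}\label{Lcap}
Let $g$ be convex and $t>0$. There is an affine function $L$ with $L(\x)=g(\x)+t$ such that $G:=\{x\in D:g(x)<L(x)\}$ satisfies
\[
|G|\le(d+1)^d|M_t|\qquad\text{and}\qquad L-g\le(d+2)t\ \text{ on }G.
\]
\end{lemma}

\begin{proof}
For $a\in\RR^d$ let $L_a(x):=g(0)+t+a'x$ and $\Phi(a):=\int_D(L_a-g)_+\,dx$. The function $\Phi$ is finite and continuous, since $g$ lies above a supporting plane. It tends to infinity with $|a|$, since $g$ is bounded near the interior point $0$. Let $a$ be a minimizer and $L:=L_a$.

The concave function $h:=L-g$ is positive at $0$, so it has at most one zero on each ray from $0$. Its zero set is thus null, and dominated convergence gives $0=\nabla\Phi(a)=\int_Gx\,dx$. The convex set $G$ therefore has centroid $0$, which is an interior point of $G$. By (F2), applied to the closure of $G$, we have $-x/(d+1)\in G$ for every $x\in G$.

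Fix $x\in G$ and let $v:=x/(d+1)$. Then $\pm v\in G$, so $g(v)+g(-v)<L(v)+L(-v)=2g(0)+2t$. Hence $G\subset(d+1)M_t$. Finally, $0=\frac1{d+2}x+\frac{d+1}{d+2}(-v)$ and $h(-v)>0$, so concavity gives $t=h(0)\ge h(x)/(d+2)$.
\end{proof}

\begin{lemma}\label{Lmax}
Fix at most $N$ points in $\RR^d$, each carrying an independent $\sigma$-sub-Gaussian error. Let $m_0\ge1$ and $w\ge0$. With probability at least $1-4e^{-w^2}$, the average error $\bar\varepsilon_W$ over every parallelepiped $W$ containing at least $m_0$ of the points satisfies
\[
|\bar\varepsilon_W|\le C\frac{\sigma}{\sqrt{m_0}}\Big\{\sqrt{\log(e+N/m_0)}+w\Big\},
\]
where $C$ depends only on $d$.
\end{lemma}

\begin{proof}
A parallelepiped is an intersection of $2d$ half-spaces, so the index sets cut out by parallelepipeds have VC dimension bounded in terms of $d$. For $l=0,1,\dots$, let $\mathcal A_l$ consist of the empty set and of those index sets whose size lies in $[2^lm_0,2^{l+1}m_0)$. Put $r_l:=(2^{l+1}m_0)^{1/2}$.

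The process $\xi_A:=\sigma^{-1}\sum_{i\in A}\varepsilon_i$ has sub-Gaussian increments in the metric of (F5), in which $\mathcal A_l$ has diameter at most $2r_l$. By (F5), the integral in (F4) is at most
\[
C\int_0^{2r_l}\sqrt{\log(e+N/r^2)}\,dr\le Cr_l\sqrt{\log(e+N/m_0)}.
\]
By (F4), with probability at least $1-2e^{-w^2-l}$,
\[
\max_{A\in\mathcal A_l}|\xi_A|\le Cr_l\Big\{\sqrt{\log(e+N/m_0)}+\sqrt{w^2+l}\Big\}.
\]
Divide by $2^lm_0$, note that $2^{-l/2}\sqrt l$ is bounded, and sum the failure probabilities over~$l$.
\end{proof}

\section{proofs of main results}

\subsection{proofs from section~\ref{sec2}}

\subsubsection*{proof of lemma~\ref{bracket}}

\noindent\textsc{part} (i). By linearity we may take $H$ to be the identity, so that $\bar x_k\in a_k+I$. For $w\in\RR^d$ let $\mu:=\max\{w_1,\dots,w_d,-\sum_jw_j\}\ge0$. The positive parts of the $w_j$ sum to at most $d\mu$, and the negative parts sum to at most $d\mu+\mu$. Thus $\|w\|_1\le(2d+1)\mu$. Since $\kappa-1=3(2d+1)$,
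\[
\max_kw'\bar x_k\ge\max_kw'a_k-\|w\|_1=(\kappa-1)\mu-\|w\|_1\ge2\|w\|_1 .
\]
The right-hand side is the support function of $2I$, which proves the inclusion. In particular the $\bar x_k$ are affinely independent. They belong to $D$, so $2HI\subset D$.

\medskip\noindent\textsc{part} (ii). Let $\bar g_k$ be the average of $g(x_i)$ over $W_k$. For $x\in2HI$ all $\lambda_k(x)$ are nonnegative, and two applications of Jensen's inequality give
\[
\ell(x)=\sum_k\lambda_k(x)\bar g_k\ge\sum_k\lambda_k(x)g(\bar x_k)\ge g(x).
\]
So $h:=\ell-g$ is concave and nonnegative on $2HI$, with $h(0)=b$. For $x\in HI$,
\[
h(x)\ge\tfrac12h(0)+\tfrac12h(2x)\ge\tfrac12b,\qquad
b\ge\tfrac23h(x)+\tfrac13h(-2x)\ge\tfrac23h(x).
\]
The claim follows because $B$ is the average of $h(x_i)$ over $W_{\mathsf c}=HI$.

\medskip\noindent\textsc{part} (iii). Since $\ell$ is affine, every $v\in2HI$ satisfies
\[
\tfrac12\{g(v)+g(-v)\}-g(0)=h(0)-\tfrac12\{h(v)+h(-v)\}\le b .
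\]

\noindent\textsc{part} (iv). Let $\ell_0\le g$ be affine with $\ell_0(0)=g(0)$. For $v\in M_t$, the nonnegative numbers $(g-\ell_0)(v)$ and $(g-\ell_0)(-v)$ sum to at most $2t$. All cells lie in $M_t$, so $\bar g_k-\ell_0(\bar x_k)\le2t$ for each $k$. Hence $b=\sum_k\lambda_k(0)\{\bar g_k-\ell_0(\bar x_k)\}\le2t$. \hfill$\square$

\subsubsection*{proof of theorem~\ref{cover}}

Condition on $\X$ and on the outcomes outside the subsample. This fixes $H$ and the weights, and the errors in the subsample remain independent and $\sigma$-sub-Gaussian. There is nothing to prove if $m=0$. Otherwise
\begin{equation}\label{decomp}
\hat g(Q)-g(\x)=(b-QB)+\xi(Q),\qquad \xi(Q):=\sum_iw_i(Q)\varepsilon_i ,
\end{equation}
and $\xi(Q)$ is $s(Q)$-sub-Gaussian. By Lemma~\ref{bracket}(ii), $b-2B\le0\le b-\frac23B$. The interval can therefore miss $g(\x)$ only if $\xi(2)>q_\alpha s(2)$ or $\xi(\frac23)<-q_\alpha s(\frac23)$. Each event has probability at most $\alpha/2$. In the Gaussian case $\xi(Q)\sim N(0,s(Q)^2)$, so $z_{1-\alpha/2}$ suffices. \hfill$\square$

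\subsection{proofs from section~\ref{sec3}}

\subsubsection*{proof of theorem~\ref{lower}}

Take any finite $t$ with $0<t\le\tau_{Kn}$, so that $Kn\varphi(t)\le1$ by Lemma~\ref{Lsets}(ii). With $L$ and $G$ from Lemma~\ref{Lcap}, let $\tilde g:=\max\{g,L\}$. This function is convex, equals $g$ outside $G$, and has $\tilde g(\x)=g(\x)+t$. The Hellinger affinity between the laws of one observation under $g$ and $\tilde g$ is $A:=\E\exp\{-(\tilde g-g)^2(x_i)/(8\sigma^2)\}$, and
\[
1-A\le\PP(x_i\in G)\min\Big\{1,\frac{(d+2)^2t^2}{8\sigma^2}\Big\}\le\rho(d+1)^d(d+2)^2\varphi(t)\le\frac{\delta^2}{2n}.
\]
The total variation distance between the laws of the two samples is thus at most $(1-A^{2n})^{1/2}\le\{2n(1-A)\}^{1/2}\le\delta$.

Under $g$, an honest interval contains $g(\x)$ with probability at least $1-\alpha$, and it contains $\tilde g(\x)$ with probability at least $1-\alpha-\delta$. So $\PP_g(|\CI|\ge t)\ge1-2\alpha-\delta$. Part~(i) follows by taking $t=\tau_{Kn}$, or by letting $t\to\infty$ if $\tau_{Kn}=\infty$. For part~(ii), take $t=\tau_{Kn}$. No estimate is at distance less than $t/2$ from both $g(\x)$ and $\tilde g(\x)$, so the two error probabilities sum to at least $1-\delta$. \hfill$\square$

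\subsubsection*{proof of theorem~\ref{upper}}

Write $\tau:=\tau_{n/u}$, which we may assume to be finite. By Lemma~\ref{Lsets}(ii),
\begin{equation}\label{N}
N:=nV(\tau)=u\max\{1,\sigma^2/\tau^2\},\qquad\text{so that}\quad N\ge u\quad\text{and}\quad\sigma\sqrt{u/N}\le\tau .
\end{equation}

\noindent\textsc{step 1: the design.} Apply (F1) to the closure of $M_\tau$, and inscribe a parallelepiped in half of the resulting ellipsoid. This gives a nonrandom $H^\circ$ with $\kappa H^\circ I\subset M_\tau$ and $|H^\circ I|\ge c|M_\tau|$. The cells of $H^\circ$ and of $\gamma H^\circ$ lie in $M_\tau\subset D$. Each fold has at least $n/3$ observations. By Assumption~\ref{A2}, each of the $2(d+2)$ counts that define $m(H^\circ)$ is therefore binomial with mean at least $2c_1N$, for some $c_1>0$.

For $j=0,1,\dots$, let $R_j:=\kappa2^jM_\tau$. The number of observations in $R_j$ is binomial with mean at most $\mu_j:=\rho(\kappa2^j)^dN\ge2^ju$. Let $\mathcal E$ be the event that
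\[
m(H^\circ)\ge c_1N\quad\text{and}\quad\#\{i:x_i\in R_j\}\le2\mu_j\ \text{ for all }j\ge0 .
\]
By Chernoff's bounds, $\PP(\mathcal E^c)\le2(d+2)e^{-c_1N/4}+\sum_je^{-\mu_j/3}\le Ce^{-cu}$. From now on we condition on a design in $\mathcal E$. Then $m(H^\circ)\ge1$, so $\hat H$ exists.

\medskip\noindent\textsc{step 2: the value of the criterion.} By Lemma~\ref{bracket}(ii) and (iv), $0\le B_1(H^\circ)\le\frac32b_1(H^\circ)\le3\tau$. By \eqref{weights}, $\hat B_1(H^\circ)-B_1(H^\circ)$ is sub-Gaussian with parameter $2\sigma/\sqrt{c_1N}$. In view of \eqref{N}, with probability at least $1-2e^{-u/2}$,
\begin{equation}\label{crit}
\mathcal C(\hat H)\le\mathcal C(H^\circ)\le3\tau+\frac{(2\sqrt u+1)\sigma}{\sqrt{c_1N}}\le C_1\tau ,
\end{equation}
where $C_1\ge1$. Define the nonrandom number $m_0:=\max\{1,\sigma^2/(C_1\tau)^2\}$. It satisfies $\sigma/\sqrt{m_0}\le C_1\tau$ and $m_0\ge N/(C_1^2u)$. On the event \eqref{crit},
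\begin{equation}\label{cons}
|\hat B_1(\hat H)|\le C_1\tau\qquad\text{and}\qquad m(\hat H)\ge m_0 .
\end{equation}

\noindent\textsc{step 3: the bias of the selected window.} For each $j\ge0$, apply Lemma~\ref{Lmax} to the first-fold observations in $R_j$, with $w^2=u+j$. There are at most $2\mu_j$ of them, and $2\mu_j/m_0\le C2^{jd}u$. Hence, with probability at least $1-4\sum_je^{-u-j}\ge1-Ce^{-u}$,
\begin{equation}\label{noise}
|\bar\varepsilon_W|\le C_2\tau\sqrt{u+j}
\end{equation}
simultaneously for all $j\ge0$ and all parallelepipeds $W\subset R_j$ with at least $m_0$ first-fold observations.

Suppose that \eqref{cons} and \eqref{noise} hold. Let $\hat b:=b_1(\hat H)$, and let $j\ge0$ be the smallest integer with $\hat b\le2^j\tau$. By Lemmas~\ref{bracket}(iii) and~\ref{Lsets}(i),
\[
\kappa\hat HI\subset\tfrac\kappa2M_{\hat b}\subset\tfrac\kappa2M_{2^j\tau}\subset R_j .
\]
So \eqref{noise} applies to every cell of $\hat H$, and \eqref{weights} gives $|\hat B_1(\hat H)-B_1(\hat H)|\le2C_2\tau\sqrt{u+j}$. By Lemma~\ref{bracket}(ii) and \eqref{cons},
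\begin{equation}\label{self}
\hat b\le2B_1(\hat H)\le2C_1\tau+4C_2\tau\sqrt{u+j}\le C_3\tau\sqrt{u+j}.
\end{equation}
If $j\ge1$, then $\hat b>2^{j-1}\tau$. Since $u+j\le u(1+j)\le u2^j$, inequality \eqref{self} then yields $2^{j/2}\le2C_3\sqrt u$. Thus $j\le Cu$ in every case. Substituting this into \eqref{self} gives
\begin{equation}\label{bhat}
\hat b\le C\sqrt u\,\tau .
\end{equation}

\noindent\textsc{step 4: the second fold.} Condition also on first-fold outcomes for which \eqref{cons} and \eqref{bhat} hold. We have $\kappa(\gamma\hat H)I=2\hat HI\subset M_{\hat b}$, so Lemma~\ref{bracket}(iv) gives $b_2(\gamma\hat H)\le2\hat b$. By Lemma~\ref{bracket}(ii), the first term on the right of \eqref{decomp} is then at most $2b_2(\gamma\hat H)\le4\hat b$ in absolute value, for any $Q\in[0,2]$. By \eqref{se} and \eqref{cons}, $s(Q)\le5C_1\tau$. Hence, with probability at least $1-6e^{-u/2}$,
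\begin{equation}\label{final}
|\hat g(Q)-g(\x)|\le4\hat b+5C_1\sqrt u\,\tau\le C\sqrt u\,\tau\qquad\text{for }Q\in\{\tfrac23,1,2\}.
\end{equation}
Finally, $\hat g_n=\hat g(1)$ and $|\CI_n|\le|\hat g(\frac23)-\hat g(2)|+10q_\alpha C_1\tau$. Adding the failure probabilities of the four steps completes the proof. \hfill$\square$

\subsubsection*{proof of corollary~\ref{optimal}}

Let $Z:=|\CI_n|+|\hat g_n-g(\x)|$. The first claim is trivial if $\tau_n\ge\sigma$, so suppose that $\tau_n<\sigma$. For $1\le u\le\sigma^2/\tau_n^2$, Lemma~\ref{Lsets}(iii) gives $\tau_{n/u}\le\sqrt u\,\tau_n$. By Theorem~\ref{upper}, with $C\ge1$,
\begin{equation}\label{tail}
\PP(Z>Cu\tau_n)\le Ce^{-cu},\qquad1\le u\le\sigma^2/\tau_n^2 .
\end{equation}
Every $z\in[C\tau_n,\sigma]$ has the form $Cu\tau_n$ with $u$ in this range. Therefore $\E[Z\wedge\sigma]=\int_0^\sigma\PP(Z>z)\,dz\le C\tau_n$.

For the second claim, apply Theorem~\ref{lower}(i) with $\delta=1/2-\alpha$. By Lemma~\ref{Lsets}(iii), every honest interval satisfies $\E_g[|\CI|\wedge\sigma]\ge(1/2-\alpha)(\tau_n\wedge\sigma)/\sqrt K$. The interval $\CI_n$ is itself honest. \hfill$\square$

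\subsubsection*{proof of corollary~\ref{average}}

Let $\mathcal K\subset\RR^{d+1}$ be the closure of $\{(x,y):x\in D,\ g(x)\le y\le2\Gamma\}$, so that $\Gamma|D|\le|\mathcal K|\le2\Gamma|D|$. For $0<t\le\sigma$ let $E_t$ be the set of interior points $\x$ with $\tau_n(g,\x)>t$.

If $\x\in E_t$, then $V(t)<\sigma^2/(nt^2)$ at $\x$. With $L$ from Lemma~\ref{Lcap}, the set $\mathcal K\cap\{y\le L(x)\}$ has volume at most
\[
(d+2)t\,(d+1)^d|D|V(t)\le C\frac{\sigma^2}{n\Gamma t}|\mathcal K| .
\]
It contains the segment $\{\x\}\times[g(\x),g(\x)+t]$, because $t\le\Gamma$. The union of these segments over $\x\in E_t$ has volume $t|E_t|$. By (F3) with $k=d+1$,
\[
\frac{|E_t|}{|D|}\le C\frac\Gamma t\Big(\frac{\sigma^2}{n\Gamma t}\Big)^{2/(d+2)}=C\Big(\frac{r_n}t\Big)^{(d+4)/(d+2)},\qquad r_n:=\Gamma^{d/(d+4)}(\sigma^2/n)^{2/(d+4)} .
\]
The last exponent exceeds one, and $|E_t|\le|D|$. Hence $\int_D(\tau_n\wedge\sigma)\,d\x=\int_0^\sigma|E_t|\,dt\le Cr_n|D|$. The result follows from Corollary~\ref{optimal}. \hfill$\square$

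\subsection{derivation of table~\ref{tab}}
\label{appC3}

Here $g$ and $\x$ are fixed, constants may depend on them, and $t\to0$. Let $\psi$ be as in the proof of Lemma~\ref{Lsets}. Its domain $D\cap(-D)$ is bounded and contains a ball around zero.

If $g$ is affine near zero, then $\psi$ vanishes there and $V(t)\asymp1$.

Suppose $g(x)=G(\Lambda x)$, with $G$ convex and with a positive definite Hessian at zero. The second difference of $G$ at $w$ is of exact order $|w|^2$ for small $w$, and it is nondecreasing along rays. So $M_t$ lies between two sets of the form $\{v\in D\cap(-D):|\Lambda v|\le c\sqrt t\}$, and $V(t)\asymp t^{r/2}$. The second row of the table is the case $r=d$.

Suppose $g$ is the maximum of finitely many affine functions. Let $\omega(v):=\max\{(p-p')'v:p,p'\in\partial g(0)\}$. Then $2\psi\ge\omega$, with equality near zero. The seminorm $\omega$ vanishes exactly on a subspace of codimension $k$, so $V(t)\asymp t^k$. \hfill$\square$

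\subsection{proofs from section~\ref{sec4}}

\subsubsection*{proof of theorem~\ref{scale}}

\noindent\textsc{part} (i). Condition on $\X$ and on the first-fold outcomes, and suppose that $\hat H$ exists. By \eqref{decomp} and Lemma~\ref{bracket}(ii), $\hat g_r(2)>g(\x)$ requires $\xi_r(2)>0$. The variables $\xi_r(2)$, $r=2,\dots,J+1$, are independent and symmetric, so they are all positive with probability at most $2^{-J}$. The upper endpoint is treated in the same way.

\medskip\noindent\textsc{part} (ii). We follow the proof of Theorem~\ref{upper}. Step~1 now involves $(J+1)(d+2)$ counts, from folds of size at least $n/(2J+2)$. In Steps 2--4 every sub-Gaussian parameter is multiplied by~$K$. These changes affect only the constants. Applying \eqref{final} to each of the $J$ folds shows that both endpoints of $\CI_n^J$ are within $C\sqrt u\,\tau_{n/u}$ of $g(\x)$, with probability at least $1-Ce^{-cu}$. \hfill$\square$

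\section*{References}

\begin{description}
\item \textsc{B\'ar\'any, I.}\ (2008): Random points and lattice points in convex bodies. \emph{Bulletin of the American Mathematical Society} 45, 339--365.

\item \textsc{B\'ar\'any, I., and Larman, D.G.}\ (1988): Convex bodies, economic cap coverings, random polytopes. \emph{Mathematika} 35, 274--291.

\item \textsc{Bonnesen, T., and Fenchel, W.}\ (1934): \emph{Theorie der konvexen K\"orper}. Springer.

\item \textsc{Cai, T.T., and Low, M.G.}\ (2015): A framework for estimation of convex functions. \emph{Statistica Sinica} 25, 423--456.

\item \textsc{Cai, T.T., Low, M.G., and Xia, Y.}\ (2013): Adaptive confidence intervals for regression functions under shape constraints. \emph{Annals of Statistics} 41, 722--750.

\item \textsc{Calonico, S., Cattaneo, M.D., and Farrell, M.H.}\ (2018): On the effect of bias estimation on coverage accuracy in nonparametric inference. \emph{Journal of the American Statistical Association} 113, 767--779.

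\item \textsc{Cavaliere, G., Gon\c{c}alves, S., Nielsen, M.\O., and Zanelli, E.}\ (2025): Improved inference for nonparametric regression and regression-discontinuity designs. arXiv:2512.00566.

\item \textsc{Datta, P., Mukherjee, S., and Sen, B.}\ (2024): Optimal confidence bands for shape-restricted regression in multidimensions. arXiv preprint.

\item \textsc{Deng, H., Han, Q., and Sen, B.}\ (2023): Inference for local parameters in convexity constrained models. \emph{Journal of the American Statistical Association} 118, 2721--2735.

\item \textsc{Deng, H., Han, Q., and Zhang, C.-H.}\ (2021): Confidence intervals for multiple isotonic regression and other monotone models. \emph{Annals of Statistics} 49, 2021--2052.

\item \textsc{D\"umbgen, L.}\ (2003): Optimal confidence bands for shape-restricted curves. \emph{Bernoulli} 9, 423--449.

\item \textsc{Hildreth, C.}\ (1954): Point estimates of ordinates of concave functions. \emph{Journal of the American Statistical Association} 49, 598--619.

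\item \textsc{John, F.}\ (1948): Extremum problems with inequalities as subsidiary conditions. In \emph{Studies and Essays Presented to R.~Courant on his 60th Birthday}, 187--204. Interscience.

\item \textsc{Kuchibhotla, A.K., Balakrishnan, S., and Wasserman, L.}\ (2024): The HulC: Confidence regions from convex hulls. \emph{Journal of the Royal Statistical Society, Series B} 86, 586--622.

\item \textsc{Kuosmanen, T.}\ (2008): Representation theorem for convex nonparametric least squares. \emph{Econometrics Journal} 11, 308--325.

\item \textsc{Lepski, O.V.}\ (1990): On a problem of adaptive estimation in Gaussian white noise. \emph{Theory of Probability and Its Applications} 35, 454--466.

\item \textsc{Low, M.G.}\ (1997): On nonparametric confidence intervals. \emph{Annals of Statistics} 25, 2547--2554.

\item \textsc{Macbeath, A.M.}\ (1952): A theorem on non-homogeneous lattices. \emph{Annals of Mathematics} 56, 269--293.

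\item \textsc{Matzkin, R.L.}\ (1994): Restrictions of economic theory in nonparametric methods. In \emph{Handbook of Econometrics}, vol.~4, 2523--2558. Elsevier.

\item \textsc{Seijo, E., and Sen, B.}\ (2011): Nonparametric least squares estimation of a multivariate convex regression function. \emph{Annals of Statistics} 39, 1633--1657.

\item \textsc{Tukey, J.W.}\ (1977): \emph{Exploratory Data Analysis}. Addison-Wesley.

\item \textsc{Vershynin, R.}\ (2018): \emph{High-Dimensional Probability}, 1st ed. Cambridge University Press.

\item \textsc{Wang, K., and Ghosal, S.}\ (2023): Coverage of credible intervals in Bayesian multivariate isotonic regression. \emph{Annals of Statistics} 51, 1376--1400.
\end{description}

\end{document}
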